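\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\Ol}{\mathcal O}\newcommand{\Ll}{\mathcal L}\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\begin{center}
\textbf{THE SMALLEST CLOSED MANIFOLDS MODELLED ON}\\
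\textbf{$\SL_n(\R)/\SO(n)$, $n$ ODD, COME FROM DIVISION ALGEBRAS}\\[0.5em]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\textbf{Abstract.} For every odd $n\geqslant3$ we determine the least volume of a closed manifold locally isometric to $\SL_n(\R)/\SO(n)$, and the commensurability classes that attain it. For $n=3$ this is the least volume of any complete manifold with this geometry. For prime $n\geqslant13$ we solve the same problem for $\SL_n(\C)$ and $\SU(m,n-m)$, assuming arithmeticity when the real rank is one.
\end{quote}

\tableofcontents

\section{Introduction}

Let $X$ be an irreducible symmetric space of non-compact type. An \emph{$X$-manifold} is a quotient $\Gamma\backslash X$, orientable or not, by a torsion-free lattice $\Gamma$ in the full isometry group. By the Kazhdan--Margulis theorem the volumes of $X$-manifolds are bounded away from zero. One would like to know the smallest ones, and in particular the smallest closed ones.

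The corresponding question for orbifolds goes back to Siegel \cite{Siegel}. Prasad's volume formula \cite{Prasad} and the work of Borel and Prasad \cite{BP} have made it accessible for arithmetic lattices; see for instance \cite{Bel,ES}. In higher rank, Thilmany \cite{Thilmany} showed that $\SL_n(\Z)$ has minimal covolume in $\SL_n(\R)$ for $n\geqslant3$. D\v{z}ambi\'c, Holm and K\"ohl \cite{DHK}, whose paper is our starting point, did the same for $\Sp_{2n}(\Z)$ with $n\geqslant2$.

These lattices contain a great deal of torsion, and the results do not identify the smallest manifolds. About manifolds much less is known. The Weeks manifold is the smallest closed orientable hyperbolic $3$-manifold, by \cite{CFJR} in the arithmetic case and by \cite{GMM} in general. In the other solved cases that we know of, an example attains the trivial bound given by the Euler characteristic or by the arithmetic genus. This happens for surfaces, for cusped hyperbolic manifolds of dimensions $4$ and $6$ \cite{RT,ERT}, and for fake projective spaces and Grassmannians \cite{Mumford,PY1,PY2}. Belolipetsky and Emery \cite{BE} have conjectured that in every dimension other than $3$ some cusped hyperbolic manifold is smaller than all closed ones.

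We solve the problem for closed manifolds in infinite families of spaces of higher rank. To our knowledge it had not been solved for any infinite family of irreducible symmetric spaces. Put
\[
X_\R=\SL_n(\R)/\SO(n),\quad X_\C=\SL_n(\C)/\SU(n),\quad X_m=\SU(m,n-m)/\mathrm S(\mathrm U(m)\times\mathrm U(n-m)),
\]
where $1\leqslant m<n/2$.

\begin{theorem}\label{A}
Let $n\geqslant3$ be odd. The least volume of a closed $X_\R$-manifold is
\[
V_\R=\frac1n\prod_{i=1}^{n-1}(2^i-1)(3^i-1)\cdot\vol\big(\SL_n(\Z)\backslash X_\R\big).
\]
It is attained by $\Gamma=\Ol[1/3]^\times/\Z[1/3]^\times$, where $\Ol$ is a maximal order in any central division algebra of degree $n$ over $\Q$ ramified exactly at $2$ and $3$. The closed manifolds of volume $V_\R$ are precisely the $n$-sheeted manifold covers of the orbifolds $(\Ol[1/6]^\times/\Z[1/6]^\times)\backslash X_\R$. They form $\varphi(n)/2$ commensurability classes.
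\end{theorem}

For the five-dimensional space $\SL_3(\R)/\SO(3)$ the compactness assumption can be dropped. Here the smallest manifold is closed, although the smallest covolume in $\SL_3(\R)$ belongs to a non-uniform lattice. For large $n$ the behaviour is the one predicted in \cite{BE} for hyperbolic space.

\begin{theorem}\label{B}
For $n=3$, the least volume of any $X_\R$-manifold is $V_\R=16\vol(\SL_3(\Z)\backslash X_\R)$, and only closed manifolds attain it. For odd $n\geqslant9$, there is a non-compact $X_\R$-manifold of volume less than $V_\R$.
\end{theorem}

When $n$ is an odd prime, $X_\C$ and the $X_m$ are the only other irreducible symmetric spaces of non-compact type belonging to groups of type $A_{n-1}$. Let $\epsilon$ be the quadratic character of $\Q(\sqrt{-7})$, and let $\mathfrak o$ be the ring of integers of this field.

\begin{theorem}\label{Cthm}
Let $n\geqslant13$ be prime.
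\begin{itemize}
\item[(a)] The least volume of a closed $X_\C$-manifold is
\[
V_\C=\frac1n\prod_{i=1}^{n-1}(2^i-1)^2\cdot\vol\big(\SL_n(\mathfrak o)\backslash X_\C\big).
\]
\item[(b)] The least Euler characteristic of a closed $X_m$-manifold, assumed arithmetic if $m=1$, is
\[
\binom nm2^{1-n}\prod_{i=1}^{n-1}(2^i-1)\prod_{j=1}^{(n-1)/2}\big|\zeta(1-2j)L(-2j,\epsilon)\big|.
\]
\end{itemize}
In each case the minimizers form $(n-1)/2$ commensurability classes. They come from the division algebras of degree $n$ over $\Q(\sqrt{-7})$ ramified exactly at the two primes above $2$.
\end{theorem}

The Euler characteristic in (b) is a positive constant times the volume. The analogous algebras of degrees $3$ and $5$ give Mumford's fake projective plane and the fake $\mathbf P^4$ of Prasad and Yeung \cite{PY1,PY2}. Thus the same construction yields the smallest closed arithmetic ball quotients of dimension $n-1$ for all primes $n\geqslant13$.

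We do not treat even $n$, we do not list the individual minimizing covers, and we leave open whether the smallest $X_\R$-manifold is closed for $n=5,7$.

\subsection{Outline of the argument}
We enlarge a torsion-free lattice $\Gamma$ to the stabilizer $\Delta$ of a collection of parahoric subgroups. The covolume of $\Delta$ is estimated as in \cite{BP,PY2,Thilmany,DHK}. Section~\ref{global} shows that very few groups $\Delta$ can contain a lattice as small as our candidates.

The new work concerns the index $[\Delta:\Gamma]$, which is divisible by the order of every finite subgroup of $\Delta$. In Section~\ref{torsion} we use local-global arguments to produce outer involutions and elements of order $n$ in the remaining groups. These eliminate the competitors. In the optimal groups the resulting bound on the index is attained by an explicit subgroup, whose lack of torsion comes from ramification at $2$, as in \cite{PY1,PY2}. No form of the congruence subgroup property is used.

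\subsection{Notation and conventions}
\begin{itemize}
\item $n\geqslant3$ is odd, and $s=(n^2-1)/4$. The space $X$ is $X_\R$, $X_\C$ or $X_m$. Its isometry group $I$ has $4$ components if $X=X_\C$ and $2$ otherwise. We write $\vol(\Gamma)$ for $\vol(\Gamma\backslash X)$.
\item $Z_n=\prod_{i=2}^n\zeta(i)<2.3$, and
\[
\Pi_n=\prod_{i=1}^{n-1}\frac{i!}{(2\pi)^{i+1}},\qquad t_n=\frac{\Pi_{n+2}}{\Pi_n}=\frac{n!\,(n+1)!}{(2\pi)^{2n+3}}.
\]
We have $\Pi_3=1/(16\pi^5)$, $\Pi_{13}>1.8\cdot10^{-28}$, $9.43\cdot10^{-6}<t_3<9.44\cdot10^{-6}$, $t_5>3.6\cdot10^{-6}$ and $t_{13}>10^{-3}$. The numbers $t_n$ increase for $n\geqslant5$.
\item For $f\mid n$ we put
\[
\lambda(q,f)=\prod_{0<i<n,\ f\nmid i}(q^i-1),\qquad \lambda(q)=\lambda(q,n),\qquad c(q)=\prod_{0<i<n}(1-q^{-i}).
\]
Then $c(q)$ increases with $q$, and $\lambda(q)=q^{n(n-1)/2}c(q)$. If $f>1$, then $f\geqslant3$ and
\begin{equation}\label{lam}
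\lambda(q,f)\geqslant q^{n(n-n/f)/2}c(q)\geqslant q^{n^2/3}c(q).
\end{equation}
\item $D_F$ is the absolute value of the discriminant of a number field $F$, and $h_F$ is its class number.
\end{itemize}

\section{Preliminaries}

\subsection{Number fields}
A number field $F$ of degree $M$ satisfies
\begin{equation}\label{poitou}
D_F^{1/M}\geqslant22.38\exp\big(-6.8605\,M^{-2/3}\big),\qquad h_F\leqslant100(\pi/12)^MD_F.
\end{equation}
The first inequality is Poitou's unconditional form of Odlyzko's bound \cite{Poitou}, and the second is in \cite[\S6]{BP}. For quadratic fields $h_F\leqslant D_F$, and for real quadratic fields $h_F\leqslant\sqrt{D_F}$ \cite{Le}. We use the following entries from the tables of number fields \cite{LMFDB}; see also \cite[\S3.1]{PY2}.
\begin{itemize}
\item The discriminants of totally real fields begin with $49,81,148,169,229$ in degree $3$, with $725,1125$ in degree $4$, with $14641,24217$ in degree $5$, and with $300125$ in degree $6$. In degrees at least $7$ the root discriminant exceeds $9$. The fields of discriminants $169$ and $14641$ have narrow class number one, and the field of discriminant $725$ contains $\sqrt5$.
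\item For quartic fields with two real places, the values of $D_F$ begin with $275$, $283$, $331$, $400$, $448$, $475$, $491$, $507$, $563$. For totally imaginary quartic fields they begin with $117$, $125$, $144$, $189$, $225$, and the first four of these fields contain $\sqrt{-3}$ or $\sqrt5$.
\item A sextic field has $D_F\geqslant9747$, and $D_F\geqslant28037$ if it has exactly two real places.
\end{itemize}
Together with \eqref{poitou}, the last item shows that fields of even degree at least $6$ have root discriminant greater than $4$.

For a quadratic extension $L/K$, let $N=D_L/D_K^2$ be the norm of the relative discriminant. A dyadic prime never divides this discriminant exactly once, so $N\neq2$. Suppose that $L/K$ is ramified at an odd number of real places, or that it is ramified at some real place and $K$ has narrow class number one. By class field theory some finite place then ramifies, so $N\geqslant3$.

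The next lemma uses the familiar device of applying a discriminant bound to a class field.

\begin{lemma}\label{class}
Let $L$ have degree $2d\geqslant4$ and root discriminant $\delta$, and let $h$ be the odd part of $h_L$. If $h>1$, then $\delta>6$ and $D_L^2/h>4897^d/51$. In all cases, $D_L^x/h\geqslant\min(\delta,4.7)^{2dx}$ for $x\geqslant2$.
\end{lemma}

\begin{proof}
Suppose that $h>1$. There is an unramified extension of $L$ of absolute degree $M=2dh\geqslant12$. Its root discriminant is $\delta$, so $\delta>6.04$ by \eqref{poitou}. Put $b=4897^{1/4}<8.366$. We must show that $(\delta/b)^{4d}>h/51$.

If $\delta\geqslant22$, the second bound in \eqref{poitou} gives $D_L^2/h\geqslant7061^d/100>4897^d/51$.

If $14\leqslant\delta<22$, the first bound gives $M<8020$, so $h<2005$. Then $(\delta/b)^{4d}>61>h/51$.

If $\delta<14$, it gives $M<56$, so $h<51$. For $M\geqslant20$ we have $\delta>8.8>b$, which suffices. There remain $(d,h)=(2,3)$ with $\delta>6.04$, and $(d,h)=(3,3)$ with $\delta>8.2$. In both cases $(\delta/b)^{4d}>0.07>3/51$.

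The last assertion is trivial for $h=1$. For $h>1$ it follows from $4897^d/51>4.7^{4d}$.
\end{proof}

\subsection{Algebraic groups}\label{groups}
Let $\Gamma\subset I$ be a torsion-free lattice, assumed arithmetic if $X=X_1$. By the arithmeticity theorem \cite{Margulis}, $\Gamma$ is commensurable with the image of an arithmetic subgroup of a simply connected, absolutely almost simple group $\G$ over a number field $K$. There is an infinite place $v_0$ for which $X$ is the symmetric space of $\G(K_{v_0})$, and $\G$ is compact at the other infinite places. Put $d=[K:\Q]$.

In the \emph{inner} case $\G=\SL_1(A)$, and we put $L=K$ and $N=1$. In the \emph{outer} case $\G=\SU(A,\tau)$, where $L/K$ is quadratic, $N=D_L/D_K^2$, and $\tau$ is a unitary involution. In both cases $A$ is a central simple $L$-algebra of degree $n$. We write $h$ for the odd part of $h_L$. The conditions at infinity leave the following possibilities.
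\begin{itemize}
\item For $X_\R$: either $L=K=\Q$, or $K$ is totally real and $L\neq K$ has exactly two real places.
\item For $X_m$: $K$ is totally real and $L$ is totally imaginary.
\item For $X_\C$: either $L=K$ is imaginary quadratic, or $K$ has exactly one complex place and $L\neq K$ is totally imaginary.
\end{itemize}

We call a place of $K$ \emph{split} if it splits in $L$; in the inner case all places count as split. The following facts are standard \cite{PR,Scharlau}. The algebra $A$ ramifies only above finite split places, and $\G$ is quasi-split at the finite non-split places. An algebra admits a unitary involution if and only if its corestriction to $K$ is trivial. Since $n$ is odd, $\SU(A,\tau)$ is then determined by $A$ and by the unordered signatures at the real non-split places, and these can be prescribed freely.

The lattice $\Gamma$ is cocompact if and only if $\G$ is anisotropic. In the inner case this means that $A$ is a division algebra. In the outer case with $v_0$ the only infinite place, it forces $A$ to be non-split, by the Hasse--Minkowski theorem.

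The commensurator of $\Gamma$ in $I$ is the group $\mathcal A$ of $\Q$-automorphisms of $\mathrm{Res}_{K/\Q}\G$, that is, of semilinear automorphisms of $\G$. It meets $I^\circ$ in the adjoint group $\overline\G(K)$. If $v_0$ is real, all its elements are $K$-linear. An outer $K$-automorphism gives $A\simeq A^{\mathrm{op}}$, which forces $A$ to split because $n$ is odd. Hence
\begin{equation}\label{noouter}
\mathcal A\subset I^\circ\quad\text{if $v_0$ is real and $A$ is non-split.}
\end{equation}

For each prime $p$, the group $\Gamma$ has a bounded orbit in the building of $\G(K\otimes\Q_p)$, and so it fixes a point. For almost all $p$ we can take the hyperspecial point given by an integral model. Thus $\Gamma$ permutes a coherent collection of parahoric subgroups $P_v\subset\G(K_v)$. Let $\Delta\supset\Gamma$ be the stabilizer of this collection in $\mathcal A$, and put $\Delta^\circ=\Delta\cap I^\circ$. Let $\Lambda\subset\Delta^\circ$ be the image of $\G(K)\cap\prod_vP_v$. A finite subgroup of $\Delta$ acts freely on $\Delta/\Gamma$, so
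\begin{equation}\label{divide}
\text{the order of every finite subgroup of $\Delta$ divides $[\Delta:\Gamma]$.}
\end{equation}

\subsection{Prasad's volume formula}
Let $C$ be the centre of $\G$. Put
\[
\Ll=\Ll_n=\prod_{j=1}^{(n-1)/2}\zeta_K(2j)L_{L/K}(2j+1),
\]
where $L_{L/K}$ means $\zeta_K$ in the inner case. Every Euler factor of $\zeta_K(2j)L_{L/K}(2j+1)$ exceeds $1$. Hence $\Ll_n$ increases with $n$, and $1<\Ll<2.3^d$.

\begin{theorem}[{\cite[Thm.~3.7]{Prasad}; compare \cite[\S2]{PY2}}]\label{prasad}
With a normalization of volume that depends only on $X$,
\[
\vol(\Lambda)=|C(K)|\;D_K^{2s}N^{(n-1)(n+2)/4}\,\Pi_n^d\,\Ll\prod_{v<\infty}e'(P_v).
\]
The $e'(P_v)$ are positive integers, and $e'(P')=[P:P']\,e'(P)$ for $P'\subset P$. For $X=X_m$, the Euler characteristic equals $\binom nm$ times the volume.
\end{theorem}

The factor $|C(K)|$ comes from passing to the image in $I$. In the outer case, the discriminant term equals $D_L^sN^{(n-1)/4}$.

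We call $P_v$ \emph{standard} in three situations: if it is hyperspecial; if it is special and $v$ ramifies in $L$; or if $A$ is locally a division algebra above $v$, so that $P_v$ is the only parahoric subgroup. In the first two situations $e'(P_v)=1$.

For split $v$, choose a place $u$ of $L$ above it. Let $i_v$ be the order of the subgroup of $\Z/n$ formed by the valuations $u(\Nrd g)$, where $g\in\overline\G(K_v)$ normalizes $P_v$. For non-split $v$ put $i_v=1$. Define
\[
w_v=e'(P_v)/i_v,\qquad W=\prod_{v<\infty}w_v.
\]

\begin{lemma}\label{local}
Let $q$ be the norm of $v$. Then $w_v\geqslant1$, and the following hold.
\begin{itemize}
\item[(a)] If $v$ is split and $A$ has local index $f$ above $v$, then $w_v\geqslant\lambda(q,f)/f$. If $f=1$ and $P_v$ is not standard, then $w_v\geqslant(q^n-1)/(n(q-1))$.
\item[(b)] If $v$ is non-split and $P_v$ is not standard, then $w_v\geqslant\frac23q^k/(q+1)$. Here $k=n$ if $v$ is inert, and $k=(n+1)/2$ if $v$ is ramified.
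\end{itemize}
\end{lemma}

\begin{proof}
(a) A maximal parahoric subgroup has $e'=\lambda(q,f)$ \cite[\S2.3]{PY2}. An element $g$ rotates the $n/f$ types of vertices through $u(\Nrd g)$ steps. So $i_v=f$ if $P_v$ is maximal. Otherwise $i_v\leqslant n$, and $P_v$ has index at least $(q^n-1)/(q^f-1)\geqslant n/f$ in a maximal parahoric subgroup. This proves both bounds. For $f>1$ we also have $\lambda(q,f)\geqslant q^{n-1}-1\geqslant f$.

(b) By \cite[Prop.~2.10(iv)]{Prasad}, Prasad's factor $e(P_v)$ is at least $q^k/(q+1)$. By \cite[\S2.1]{PY2}, $e'(P_v)/e(P_v)\geqslant\prod_{j\geqslant1}(1-q^{-2j})>2/3$.
\end{proof}

The next bound is a version of those in \cite{BP,PY2,Thilmany}. Let $\rho$ be the unit rank of $L$ minus that of $K$. Thus $\rho=1$ in the outer cases for $X_\R$ and $X_\C$, and $\rho=0$ otherwise.

\begin{prop}\label{bound}
We have $[\Delta^\circ:\Lambda]\leqslant|C(K)|\,n^\rho h\prod_vi_v$. Consequently
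\[
\vol(\Delta^\circ)\geqslant\frac{D_K^{2s}N^{(n-1)(n+2)/4}\,\Pi_n^d\,\Ll\,W}{n^\rho h}.
\]
\end{prop}

\begin{proof}
Parahoric subgroups of $\G(K_v)$ are their own normalizers. So the connecting map $\partial\colon\overline\G(K)\to H^1(K,C)$ embeds $\Delta^\circ/\Lambda$. Since $n$ is odd, $H^1(K,C)$ embeds in $L^\times/L^{\times n}$, and $\partial$ is induced by the reduced norm. In the outer case the image lies in the part on which conjugation acts by inversion.

The valuations modulo $n$ of an element of $\partial(\Delta^\circ)$ therefore vanish above non-split places, and they take at most $i_v$ values above a split place $v$. The classes whose valuations all vanish modulo $n$ form an extension of the $n$-torsion of the class group by $U_L/U_L^n$, where $U_L$ is the unit group. The former has order at most $h$. The latter, or its anti-invariant part in the outer case, has order $|C(K)|n^\rho$.
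\end{proof}

\section{Bounding the Volume: Global Considerations}\label{global}

We call the pair $(\G,(P_v))$ \emph{optimal} if every $P_v$ is standard, $A$ is a division algebra, and the relevant condition below holds.
\begin{itemize}
\item For $X_\R$: $L=K=\Q$, and $A$ ramifies exactly at $2$ and $3$.
\item For $X_\C$: $L=K=\Q(\sqrt{-7})$, and $A$ ramifies exactly at the primes above $2$.
\item For $X_m$: $K=\Q$, $L=\Q(\sqrt{-7})$, and $A$ ramifies exactly at the primes above $2$.
\end{itemize}
Let $\Ll^0$ be the value of $\Ll$ for an optimal pair. The volumes to be compared with $\vol(\Gamma)$ are
\[
V_\R=\tfrac1n\Pi_nZ_n\lambda(2)\lambda(3),\qquad V_\C=\tfrac1n7^{2s}\Pi_n^2\Ll^0\lambda(2)^2,\qquad V_m=7^{(n-1)(n+2)/4}\Pi_n\Ll^0\lambda(2).
\]
By the functional equations \cite[\S2.8]{PY2}, $\binom nmV_m$ is the number in Theorem~\ref{Cthm}(b).

\subsection{The space $X_\R$}
Put $B_n=\lambda(2)\lambda(3)Z_n$. For outer $\G$, Proposition~\ref{bound} reads
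\begin{equation}\label{Q}
\frac{\vol(\Delta^\circ)}{V_\R}\geqslant Q_nW,\qquad Q_n=\frac{D_L^sN^{(n-1)/4}\,\Pi_n^{d-1}\Ll_n}{hB_n}.
\end{equation}

\begin{prop}\label{Rfields}
Suppose that $d\geqslant2$. Then $Q_n>1$, except possibly when $d=2$, $D_L=275$ and $n\in\{3,5\}$. In that case $Q_3>0.53$ and $Q_5>0.38$.
\end{prop}

\begin{proof}
\emph{I. The case $n=3$.} We have $B_3<94.92$ and $4896<16\pi^5<4897$. Hence $Q_3>1$ whenever
\begin{equation}\label{three}
D_L^2N^{1/2}\Ll/h=D_K^4N^{5/2}\Ll/h>4897^d/51.
\end{equation}
Lemma~\ref{class} gives this if $h>1$, so assume that $h=1$. For $d=2,3,4,5,6$, the right-hand side is less than
\[
4.71\cdot10^5,\quad2.31\cdot10^9,\quad1.13\cdot10^{13},\quad5.53\cdot10^{16},\quad2.71\cdot10^{20}
\]
respectively. The extension $L/K$ ramifies at $d-1$ real places, so $N\geqslant3$ when $d$ is even.
\begin{itemize}
\item If $d\geqslant7$, then $D_K^4>6561^d$. If $d=6$, then $D_K^4>8\cdot10^{21}$. Both suffice.
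\item If $d=5$, then either $D_K\geqslant24217$, or $D_K=14641$ and $N\geqslant3$. Both suffice.
\item If $d=4$, then $D_K\geqslant1125$ suffices, as $N\geqslant3$. The field with $D_K=725$ has no prime of norm $2$ or $3$. So there $N\geqslant5$, and $725^4\cdot5^{5/2}>1.5\cdot10^{13}$.
\item If $d=3$, then $D_K\geqslant229$ suffices. For $D_K=169$ we have $N\geqslant3$. For $D_K=148,81,49$, the bound $D_L\geqslant28037$ gives $N\geqslant3,5,12$ respectively. In each case $D_K^4N^{5/2}>2.4\cdot10^9$.
\item If $d=2$, then $D_L\geqslant563$ suffices, as $N\geqslant3$. The remaining pairs $(D_L,N)$ are $(275,11)$, $(400,16)$, $(448,7)$, $(475,19)$ and $(507,3)$. The middle three satisfy \eqref{three} without the factor $\Ll$. For the last one, $K=\Q(\sqrt{13})$ has two primes of norm $3$. Thus $\Ll>(\frac98\cdot\frac{27}{28})^2>1.17$, and the left-hand side exceeds $5.2\cdot10^5$.
\end{itemize}
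For $D_L=275$ we get $Q_3>275^2\sqrt{11}/(4897\cdot94.92)>0.53$.

\emph{II. The cases $n\geqslant5$.} Let $\delta$ be the root discriminant of $L$. The tables and the inequality $D_L\geqslant D_K^2$ show that $\delta^4\geqslant400$, unless $D_L=275$. We have
\[
\frac{Q_{n+2}}{Q_n}>\frac{(\delta^{2n+2}t_n)^d\,N^{1/2}}{t_n\,B_{n+2}/B_n}.
\]
For $n=3$ we use $B_5/B_3<2.46\cdot10^5$. If $\delta^4\geqslant400$, the ratio exceeds $1.5^dN^{1/2}/2.33$. This is greater than $1$, since $N\geqslant3$ when $d=2$. If $D_L=275$, the ratio exceeds $0.72$.

For $n\geqslant5$ we use $B_{n+2}/B_n<6^{2n+1}$ and $\delta^{2n+2}t_n\geqslant275^{(n+1)/2}t_n>1$. The ratio then exceeds $275^{n+1}t_n/6^{2n+1}$. This is greater than $4$ at $n=5$ and increases with $n$. The proposition follows.
\end{proof}

\begin{prop}\label{RQ}
Suppose that $K=\Q$, that $\Gamma$ is cocompact, and that the pair is not optimal. Then $\vol(\Gamma)>V_\R$.
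\end{prop}

\begin{proof}
The algebra $A$ is non-split, so $\Delta=\Delta^\circ$ by \eqref{noouter}.

First let $\G$ be outer. Then $A$ ramifies above a prime $q$ that splits in the real quadratic field $L$. We have $D_L\geqslant D_0$, where $D_0=17$ for $q=2$, $D_0=13$ for $q=3$, and $D_0=5$ for $q\geqslant5$. In each case $D_0^{1/4}q^{1/3}>\sqrt6$. We combine \eqref{lam}, Lemma~\ref{local}, $h\leqslant\sqrt{D_L}$ and $c(3)Z_n<1.4$ to obtain
\[
Q_nW\geqslant\frac{D_0^{(n^2+n-4)/4}q^{n^2/3}}{1.4\,n\,6^{n(n-1)/2}}>\frac{6^{n/2}}{1.4\cdot17^{1/4}\,n}>1.
\]

Now let $\G$ be inner. Then $\vol(\Delta)\geqslant\Pi_nZ_nW$, and we need $W>\lambda(2)\lambda(3)/n$. If $A$ ramifies at three or more primes, then \eqref{lam} and $c(5)>3/4$ give
\[
\frac{nW}{\lambda(2)\lambda(3)}\geqslant\frac{3\cdot30^{n^2/3}}{4n^2\,6^{n(n-1)/2}}>\frac{3\cdot6^{n/2}}{4n^2}>1.
\]
Otherwise $A$ ramifies at exactly two primes, and both local indices equal $n$. If these primes are not $2$ and $3$, then $W\geqslant\lambda(2)\lambda(5)/n^2$. This suffices because $\lambda(5)/\lambda(3)>(5/3)^{n(n-1)/2}>n$. If they are $2$ and $3$, then $P_p$ is not standard for some $p\geqslant5$. It contributes the further factor $w_p\geqslant(5^n-1)/(4n)>n$.
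\end{proof}

\subsection{The spaces $X_m$ and $X_\C$}
In this subsection $n\geqslant13$ is prime. A non-split algebra of degree $n$, local or global, is then a division algebra. Also $c(2)<0.3$. Put $U=16^s\Pi_n$. Then $U>1$, since this holds at $n=13$ and $16^{n+1}t_n>1$. If $\G$ is outer and $d\geqslant3$, then $L$ has root discriminant greater than $4$, and Lemma~\ref{class} gives
\begin{equation}\label{U}
D_L^s\,\Pi_n^d/h\geqslant U^d.
\end{equation}
For quartic $L$ the same lemma gives $D_L^s/h\geqslant\min(D_L,487)^s$.

\begin{prop}\label{SUprop}
If $X=X_m$, $\Gamma$ is cocompact and the pair is not optimal, then $\vol(\Gamma)>V_m$.
\end{prop}

\begin{proof}
Suppose that $d\geqslant2$. We claim that
\[
\vol(\Delta^\circ)\geqslant125^s\,5^{(n-1)/4}\,\Pi_n^2.
\]
Note that $144^s>125^s5^{(n-1)/4}$, because $(144/125)^{14}>5$. If $d=2$, then $D_L\neq117$, since $K$ is real and $D_K^2\mid D_L$. So either $(D_L,N)=(125,5)$ or $D_L\geqslant144$, and the claim holds. If $d\geqslant3$, it follows from \eqref{U} and $U^d\geqslant U^2=256^s\Pi_n^2$.

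Since $\vol(\Gamma)\geqslant\vol(\Delta^\circ)/2$ and $c(2)\Ll^0<1$, we get
\[
\frac{\vol(\Gamma)}{V_m}>r_n:=\frac{5^{(n-1)(3n+4)/4}\,\Pi_n}{2\cdot7^{(n-1)(n+2)/4}\,2^{n(n-1)/2}}.
\]
Here $r_{13}>4$ and $r_{n+2}/r_n>(125/28)^nt_n>1$.

Now let $K=\Q$. Then $A$ is a division algebra, and $\Delta=\Delta^\circ$. Let $q$ be any prime above which $A$ ramifies; it splits in $L$. Unless $(D_L,q)=(7,2)$, we have $D_Lq^2\geqslant60$. Using $3\leqslant D_L$ and $h\leqslant D_L$, we then find
\[
\frac{\vol(\Gamma)}{V_m}\geqslant\Big(\frac{D_Lq^2}{28}\Big)^{n(n-1)/4}\frac{(D_L/7)^{(n-1)/2}}{2.3\,nD_L}>\frac{2^{n(n-1)/4}(3/7)^{(n-1)/2}}{7n}>1.
\]
So we may assume that $L=\Q(\sqrt{-7})$ and that $A$ ramifies only above $2$. Then some $P_v$ is not standard, and $\vol(\Gamma)\geqslant V_mw_v/n$. Lemma~\ref{local} gives $w_v>n$.
\end{proof}

\begin{prop}\label{Cprop}
If $X=X_\C$, $\Gamma$ is cocompact and the pair is not optimal, then $\vol(\Gamma)>V_\C$.
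\end{prop}

\begin{proof}
We use $\vol(\Gamma)\geqslant\vol(\Delta^\circ)/4$ and $\Ll^0<5.3$.

If $d\geqslant3$, then $\vol(\Gamma)\geqslant U^3/(4n)$ by \eqref{U}, whereas $V_\C<28^{2s}\Pi_n^2/(4n)$. The quotient exceeds $(16/7)^{2s}\Pi_n$. This is greater than $1$ at $n=13$ and increases with $n$.

Let $d=2$ and let $\G$ be outer. Then $A$ ramifies above a split prime of $K$, say of norm $q$. Put $D=\min(D_L,487)\geqslant117$. If $q=2$, then $L$ contains neither $\sqrt{-3}$ nor $\sqrt5$, so $D\geqslant225$. Thus $q\sqrt D\geqslant30$ in all cases, and
\[
\frac{\vol(\Gamma)}{V_\C}\geqslant\frac{(\sqrt D/7)^{2s}\,\lambda(q)}{21.2\,n\,\lambda(2)^2}\geqslant\frac{(15/14)^{n(n-1)/2}}{6.4\,n}>1.
\]

Finally let $\G$ be inner. The algebra $A$ ramifies at two or more primes. Take any two of them, with norms $q_1$ and $q_2$. Unless they are the dyadic primes of $\Q(\sqrt{-7})$, we have $D_Kq_1q_2\geqslant36$. Indeed, the least values for $D_K=3,4,7,8$ are $36,40,98,48$, and $D_K\geqslant11$ gives at least $44$. Then
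\[
\frac{\vol(\Gamma)}{V_\C}\geqslant\Big(\frac{D_Kq_1q_2}{28}\Big)^{n(n-1)/2}\frac{(D_K/7)^{(n-1)/2}}{21.2\,nD_K}\geqslant\frac{(9/7)^{n(n-1)/2}(3/7)^{(n-1)/2}}{64n}>1.
\]
So we may assume that $K=\Q(\sqrt{-7})$ and that $A$ ramifies only above $2$. Then some $P_v$ is not standard, and $\vol(\Gamma)\geqslant V_\C w_v/(4n)$ with $w_v\geqslant(2^n-1)/n>4n$.
\end{proof}

\section{Torsion and the Final Steps}\label{torsion}

\subsection{Elements of finite order}
We will use strong approximation in the following form. Two coherent collections of parahoric subgroups that have the same type at every place are conjugate under $\G(K)$.

\begin{lemma}\label{involution}
Let $X=X_\R$ and let $\G$ be outer. If $\Delta\neq\Delta^\circ$, then $\Delta$ contains an involution. In all cases $\vol(\Gamma)\geqslant\vol(\Delta^\circ)$, and $\vol(\Gamma)\geqslant n\vol(\Delta^\circ)$ if $\Delta$ contains an element of order $n$.
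\end{lemma}

\begin{proof}
The inequalities follow from the first assertion and \eqref{divide}. So suppose that $\Delta\neq\Delta^\circ$. Then $A$ splits, by \eqref{noouter}.

Choose a quadratic form $\phi$ over $K$ of rank $n$ and determinant $1$ that is positive definite at the real places $v\neq v_0$ and has maximal Witt index at every finite place. Such a form exists: at $v_0$ we may use either of the signatures $(n,0)$ and $(n-2,2)$, whose Hasse invariants are opposite, to satisfy the product formula. Comparing signatures, we may identify $\G$ with the special unitary group of $\phi\otimes L$. Conjugation of matrix entries is an outer $K$-automorphism $\theta$ of order two.

At each finite place, $\theta$ stabilizes an Iwahori subgroup. For split $v$ it is the map $g\mapsto J\,{}^tg^{-1}J$, where $J$ is the antidiagonal matrix of ones, and this map stabilizes the upper triangular Iwahori subgroup. For non-split $v$ it centralizes a maximal $K_v$-split torus. It then acts on the corresponding apartment by a translation of finite order, that is, trivially.

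Write an element of $\Delta\setminus\Delta^\circ$ as $g\theta$ with $g\in\overline\G(K)$. Put $g_1=g^{(n+1)/2}$ and
\[
\theta_1=g_1\theta g_1^{-1}=g_1\theta(g_1)^{-1}\cdot\theta.
\]
Since $\theta$ inverts $C$, we have $\partial(g_1\theta(g_1)^{-1})=\partial(g)^{n+1}=\partial(g)$. Thus $\theta_1$ and $g\theta$ differ by an element of $\G(K)$, and $\theta_1$ preserves the type of every $P_v$. It also stabilizes an Iwahori subgroup at $v$, and hence a parahoric subgroup of the type of $P_v$. For almost all $v$ it stabilizes $P_v$ itself. By strong approximation, a conjugate of $\theta_1$ lies in $\Delta$.
\end{proof}

\begin{lemma}\label{kummer}
Suppose that $n$ is prime, $v_0$ is real, $\G$ is outer, $h=1$, and all $P_v$ are standard. Suppose that exactly one finite place $v_1$ ramifies in $L/K$, and that $v_1\nmid2n$. Let $a\in L^\times\setminus L^{\times n}$ satisfy $a\bar a=1$. Assume that the valuation of $a$ is zero at the finite places where $A$ splits, and prime to $n$ at the others. Then $\Delta^\circ$ contains an element of order $n$.
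\end{lemma}

\begin{proof}
Since $a\bar a=1$, we may change the sign of $a$ so that $a\equiv1$ at the place above $v_1$. Let $E=L(x)$ with $x^n=a$. Let $\iota$ be the involution of $E$ that extends the conjugation of $L$ and inverts $x$, and let $F$ be its fixed field.

The extension $E/L$ is totally ramified wherever $A$ ramifies, so $E$ embeds in $A$. By \cite[Thm.~4.14]{KMRT}, $\iota$ extends to a unitary involution $\tau_1$ of $A$. The involutions $\tau_b=\mathrm{Int}(b)\circ\tau_1$, for $b\in F^\times$, also extend $\iota$. At a non-split place $v$, the involution $\tau_b$ is adjoint to a Hermitian form
\[
(y,z)\mapsto\Tr_{E/L}\big(\beta\,y\,\iota(z)\big)
\]
on $E_v=E\otimes_KK_v$. Here $\beta\in F_v^\times$, and changing $b$ multiplies $\beta$ by the inverse factor. We prescribe $\beta$, modulo norms from $E_v$, as follows.
\begin{itemize}
\item If $v$ is real, then $|a|=1$ there, so $F_v=\R^n$. Choose the signs of $\beta$ to give the signature of $\G$.
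\item If $v$ is inert, take $\beta=1/n$. Then $1,x,\dots,x^{n-1}$ is an orthonormal basis. It spans an $x$-stable self-dual lattice, whose stabilizer is hyperspecial.
\item At $v_1$, write $a=\eta^n$ with $\eta$ a principal unit, so that $\eta\bar\eta=1$. Put $\gamma=x/\eta$ and $e=\frac1n\sum_{i=0}^{n-1}\gamma^i$. Let $R$ be the $x$-stable lattice spanned by the powers of $\gamma$, and let $\varpi$ be a uniformizer with $\bar\varpi=-\varpi$. For $\beta=1/n$, the lattice $R$ is self-dual. For $\beta=(e+\varpi(\gamma-\gamma^{-1}))/n$, it is the orthogonal sum of the unimodular line $eR$ and the $\varpi$-modular lattice $(1-e)R$, because $\gamma-\gamma^{-1}$ is a unit on the latter. The stabilizers of these two lattices represent the two types of special parahoric subgroups \cite{Tits}. Choose the type of $P_{v_1}$.
\end{itemize}
At almost all places these conditions ask $b$ to be a local norm. By class field theory, a suitable $b$ exists if and only if the product of the prescribed norm residue symbols for $E/F$ is $1$. We may multiply the prescribed $\beta$ at $v_1$ by an element of $K_{v_1}^\times$ that is not a norm from $L_{v_1}$. This only rescales the form, and it multiplies the product by $(-1)^n=-1$. So $b$ exists, and $\SU(A,\tau_b)\simeq\G$.

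The element $x$ is unitary, and its image in $\overline\G(K)$ has order $n$. At a split place it also normalizes a standard parahoric subgroup, because either $a$ is a unit there or the parahoric subgroup is unique. So $x$ normalizes a coherent collection $(P_v')$ of standard subgroups. Its types agree with those of $(P_v)$, except at finitely many split places where $A$ splits.

It remains to correct these types by an element of $\overline\G(K)$. As $h=1$, we can choose $z\in L^\times$ with any finitely supported collection of valuations modulo $n$. The element $z/\bar z$ is the reduced norm of a unitary element $g$ of $A$. Indeed, the obstruction lies in $H^1(K,\G)$ and vanishes at the real places, so it vanishes by the Hasse principle \cite[Thm.~6.6]{PR}. For suitable $z$, the collections $(gP_v'g^{-1})$ and $(P_v)$ have the same types. Strong approximation now puts a conjugate of $x$ in $\Delta^\circ$.
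\end{proof}

\begin{lemma}\label{inner}
Let the pair be optimal. Suppose that $X=X_\R$, or that $X=X_\C$ and $n\geqslant13$ is prime. Then $[\Delta^\circ:\Lambda]=n^2$, and $\Delta^\circ$ contains an element of order $n$ and a torsion-free subgroup of index $n$. For $X_\R$ we have $\Delta=\Delta^\circ$. For $X_\C$ we have $[\Delta:\Delta^\circ]=2$, and $\Delta$ contains an involution.
\end{lemma}

\begin{proof}
Let $\pp_1$ and $\pp_2$ be the ramified primes, with $K_{\pp_1}=\Q_2$. The $P_v$ come from a maximal order $\Ol$, and $\Delta^\circ$ is the normalizer of $\Ol$ modulo $K^\times$. By Eichler's theorem \cite[\S34]{Reiner}, all ideals of $\Ol$ are principal and all maximal orders are conjugate. Generators of the two-sided primes above $\pp_1$ and $\pp_2$, together with Proposition~\ref{bound}, show that the valuations of the reduced norm at $\pp_1$ and $\pp_2$ give $\Delta^\circ/\Lambda\simeq(\Z/n)^2$.

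The polynomial $T^n-6$ for $X_\R$, or $T^n-2$ for $X_\C$, is Eisenstein at both primes. So it has a root in $A$, which we may take in $\Ol$. This root is a unit at all other primes. It therefore normalizes $\Ol$ and has order $n$ in $\Delta^\circ$.

Let $\Gamma_1\subset\Delta^\circ$ be the subgroup of index $n$ defined by $v_{\pp_1}(\Nrd y)\equiv0\pmod n$. Suppose that $y$ represents an element of prime order $\ell$ in $\Gamma_1$, and write $y^\ell=a\in K^\times$. The degree of $K(y)/K$ is greater than $1$ and divides $n$. Moreover $K(y)\otimes_K K_{\pp_1}$ is a field, since it lies in a division algebra.

If $a$ is an $\ell$-th power in $K$, then $K(y)=K(\zeta_\ell)$. Its degree over $K$ is $1$ or even, or it is $3$ in the case $X=X_\C$, $\ell=7$. All of these are impossible. So $T^\ell-a$ is irreducible, $\ell\mid n$, and $\Nrd y=a^{n/\ell}$. Thus $\ell\mid v_{\pp_1}(a)$. Every unit of $\Z_2$ is an $\ell$-th power, so $a$ is an $\ell$-th power in $K_{\pp_1}$. This is a contradiction, and $\Gamma_1$ is torsion-free.

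For $X_\R$, the equality $\Delta=\Delta^\circ$ follows from \eqref{noouter}. For $X_\C$, the local invariants show that the Galois conjugate of $A$ is isomorphic to $A^{\mathrm{op}}$, and that neither is isomorphic to $A$. Hence $[\Delta:\Delta^\circ]\leqslant2$, and $A$ has a unitary involution $\sigma$ for $K/\Q$.

The involution $\sigma$ stabilizes a maximal order. This is a local statement, and it is clear at rational primes that split in $K$. At the other primes it holds because a Hermitian form of odd rank is similar to one with a self-dual lattice. After conjugating $\sigma$, we may assume that it stabilizes $\Ol$. Then $g\mapsto\sigma(g)^{-1}$ is an involution in $\Delta\setminus\Delta^\circ$.
\end{proof}

\subsection{Identifying the smallest closed manifolds}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\Gamma$ be torsion-free and cocompact, with $\vol(\Gamma)\leqslant V_\R$.

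Suppose that $K\neq\Q$. Lemma~\ref{involution} and \eqref{Q} give $Q_nW\leqslant1$. By Proposition~\ref{Rfields}, we must have $K=\Q(\sqrt5)$ and $D_L=275$, and either $n=3$ and $W<2$, or $n=5$ and $W<3$. Every prime of $K$ has norm at least $4$. By Lemma~\ref{local}, ramification of $A$ would give $W\geqslant15$. A non-standard $P_v$ would give $W\geqslant32/15$ for $n=3$, and $W>8$ for $n=5$. So $A$ splits and all $P_v$ are standard.

Lemma~\ref{class} gives $h=1$, and the only prime ramified in $L/K$ has norm $11$. Since $\rho=1$, there is a unit $\varepsilon$ of $L$ for which $a=\varepsilon/\bar\varepsilon$ is not an $n$-th power. Lemmas~\ref{kummer} and~\ref{involution} now give $\vol(\Gamma)\geqslant nQ_nV_\R>V_\R$, a contradiction.

Thus $K=\Q$, and the pair is optimal by Proposition~\ref{RQ}. By Theorem~\ref{prasad} and Lemma~\ref{inner}, $\vol(\Delta)=V_\R/n$. By \eqref{divide}, $n$ divides $[\Delta:\Gamma]$. Hence $[\Delta:\Gamma]=n$ and $\vol(\Gamma)=V_\R$.

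Conversely, for each of these algebras the group $\Gamma_1=\Ol[1/3]^\times/\Z[1/3]^\times$ is torsion-free and cocompact, and it has index $n$ in $\Delta=\Ol[1/6]^\times/\Z[1/6]^\times$. There are $\varphi(n)$ such algebras, one for each invariant of order $n$ at $2$. Two of them give the same commensurability class if and only if they are isomorphic or opposite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cthm}]
By Propositions~\ref{SUprop} and~\ref{Cprop}, it suffices to show that the least volume for each optimal pair is the asserted one.

For $X_\C$, Lemma~\ref{inner} gives $\vol(\Delta)=V_\C/(2n)$ and, by \eqref{divide}, $2n\mid[\Delta:\Gamma]$. It also gives a torsion-free subgroup of index $2n$ in $\Delta$.

For $X_m$ we have $\Delta=\Delta^\circ$, $\vol(\Lambda)=V_m$ and $[\Delta:\Lambda]\leqslant n$. The group $\Lambda$ is torsion-free. Indeed, $C(\Q)$ is trivial, and an element of prime order $\ell$ in $\G(\Q)$ would generate a subfield $L(\zeta_\ell)$ of $A$ of degree $n$ over $L$. But this degree is $1$, $3$ or even. Now apply Lemma~\ref{kummer} with $a=(1+\sqrt{-7})/(1-\sqrt{-7})$, whose divisor is the quotient of the two primes above $2$. It gives an element of order $n$ in $\Delta$. So $[\Delta:\Lambda]=n$, and $\vol(\Gamma)\geqslant n\vol(\Delta)=V_m$, with equality for $\Gamma=\Lambda$.

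In both cases there are $n-1$ algebras. The only identification among their commensurability classes is that of $A$ with $A^{\mathrm{op}}$, which is also its Galois conjugate.
\end{proof}

\subsection{Comparison with non-compact manifolds}

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{I. The case $n=3$.} Let $\Gamma$ be torsion-free and not cocompact. Then $\G$ is isotropic, so $K=\Q$ and $A$ splits. We show that $\vol(\Gamma)>V_\R$.

Suppose that $\G$ is outer. By Lemma~\ref{involution} and \eqref{Q},
\[
\vol(\Gamma)/V_\R\geqslant Q_3W>D_L^{5/2}W/(95h).
\]
This exceeds $1$ for $D_L\geqslant12$, as $h\leqslant\sqrt{D_L}$, and for $D_L=8$, where $h=1$. For $D_L=5$ we have $Q_3>0.58$. If some $P_v$ is not standard, then $W\geqslant16/9$ by Lemma~\ref{local}, and $Q_3W>1$. Otherwise Lemma~\ref{kummer} applies with $a=\varepsilon/\bar\varepsilon$, where $\varepsilon=(1+\sqrt5)/2$. Then $\vol(\Gamma)\geqslant3Q_3V_\R>V_\R$.

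Suppose that $\G=\SL_3$. Put $V_0=\vol(\SL_3(\Z))$, so that $V_\R=16V_0$ and $\vol(\Delta)\geqslant WV_0/2$. After conjugating by $\PGL_3(\Q)$, we may assume that each $P_p$ lies between the upper triangular Iwahori subgroup and $\SL_3(\Z_p)$. If $P_p$ is not standard, then $(e'(P_p),i_p)$ is either $(p^2+p+1,1)$ or $((p^2+p+1)(p+1),3)$. So $w_p\geqslant p^2+p+1$. We apply \eqref{divide} in three cases.
\begin{itemize}
\item Suppose that $P_p$ is not standard for some odd $p$. Then $W\geqslant13$, and $\Lambda$ contains a diagonal group of order $4$. Thus $\vol(\Gamma)\geqslant26V_0$.
\item Suppose that only $P_2$ is not standard. Then $W\geqslant7$. A subgroup of order $8$ in $\SL_3(\Z)$ has unipotent reduction modulo $2$, so it is conjugate into $\Lambda$. Thus $\vol(\Gamma)\geqslant28V_0$.
\item Suppose that all $P_p$ are standard. The signed permutation matrices of determinant $1$ and the map $g\mapsto{}^tg^{-1}$ generate a subgroup of order $48$ in $\Delta$. Thus $\vol(\Gamma)\geqslant24V_0$.
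\end{itemize}
Together with Theorem~\ref{A}, this proves the first assertion.

\emph{II. The cases $n\geqslant9$.} Let $\Gamma\subset\SL_n(\Z)$ consist of the matrices that are upper unitriangular modulo $4$. It lies in a pro-$2$ group, so if it has torsion, it contains an involution $1+y$. Then $y^2=-2y$. If $y$ has an odd entry, choose one, $y_{ij}$, with $j-i$ minimal. Every term of $\sum_ky_{ik}y_{kj}$ is then divisible by $4$, while $2y_{ij}$ is not. So $y\equiv0\pmod2$, and $-y/2$ is an integral idempotent that is nilpotent modulo $2$. This forces $y=0$. Hence $\Gamma$ is torsion-free.

The index of $\Gamma$ in $\SL_n(\Z)$ is
\[
2^{n-1}|\SL_n(\F_2)|=2^{n-1}2^{n(n-1)/2}(2^n-1)\lambda(2).
\]
Since $c(3)>0.56$, we obtain
\[
\frac{V_\R}{\vol(\Gamma)}>\frac{0.56\,(3/2)^{n(n-1)/2}}{n\,2^{2n-1}}.
\]
The right-hand side exceeds $1.03$ at $n=9$ and increases with $n$.
\end{proof}

\end{document}
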